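\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Seg}{\mathcal{S}}

\title{A Quasi-Polylogarithmic Approximation for Independent Set of Segments and Convex Polygons in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geometric independent set problems ask for a largest, or heaviest, collection of pairwise disjoint objects among $n$ given objects in the plane. For arbitrary polygons there is a QPTAS [Adamaszek, Har-Peled, and Wiese, JACM'19]. In polynomial time, however, the best known ratios are $n^{\eps}$ [Fox and Pach, SODA'11] and $\OPT^{\eps}$ [Cslovjecsek, Pilipczuk, and W\k{e}grzycki, SODA'24], even for unweighted line segments.

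We give a deterministic polynomial-time algorithm with ratio $2^{O((\log\log k)^9)}$, where $k\le n$ is the number of objects in an optimal solution. It handles arbitrary weights and all connected $x$-monotone objects. These include segments and convex polygons with any number of directions.

The known schemes cut the optimum recursively and spend $\log n$ bits on guessing each object of a cut. We show that these objects can be replaced by stand-ins that cost very few bits on average. To use such stand-ins we prove a separator theorem for objects with different prices, which may be of independent interest.
\end{abstract}

\section{Introduction}

Selecting many disjoint objects from a given family is a basic packing problem, with applications to map labeling and chip manufacturing. In the plane it has a quasi-polynomial time approximation scheme (QPTAS)~\cite{AW13,AHW19}. The main question in the area is how much of this guarantee survives in polynomial time.

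For axis-parallel rectangles a great deal survives. Grandoni, Kratsch, and Wiese~\cite{GKW19} gave a parameterized approximation scheme, by confining a near-optimal solution to regions that are cheap to guess. Constant-factor approximations in polynomial time followed~\cite{Mitchell21,Galvez21}. Once the objects may point in arbitrary directions, the picture is different: to our knowledge no subpolynomial ratio is known, even for segments. In this paper we obtain a quasi-polylogarithmic ratio.

\subsection{Our results and techniques}

A \emph{monotone object} is a compact connected subset of the plane that meets each vertical line in a (possibly empty) interval. Examples are segments, convex polygons, and $x$-monotone polygons and polygonal curves. We are given $n$ monotone objects with positive weights $w$. A set of objects is \emph{independent} if they are pairwise disjoint.

We assume that two operations take polynomial time: comparing extreme $x$-coordinates of objects, and testing whether one object lies strictly below another over the interval between two such coordinates. This holds for polygonal objects given by their vertices.

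\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given weighted monotone objects, computes an independent set of weight at least
\[
w(I)\,/\,2^{O((\log\log k)^9)}
\]
for every $k\ge4$ and every independent set $I$ with $|I|\le k$.
\end{theorem}

The exponent of the running time is an absolute (large) constant. In the unweighted case the ratio is $2^{O((\log\log\OPT)^9)}=\OPT^{o(1)}$. By greedy covering, the chromatic number of the intersection graph can be approximated within $2^{O((\log\log n)^9)}$ as well. We have not tried to optimize the exponent $9$.

To explain the proof, we recall where the earlier ratios come from. An optimal solution can be split in a balanced way by a closed curve that runs along $t$ of its objects and destroys an $O(1/t)$ fraction of the others. There are $\log k$ levels of splitting, so we need $t\approx\log k$ to keep a constant fraction. Guessing such a curve takes $t\log n$ bits. In polynomial time we can afford only a constant $t$, which gives the ratio $k^{O(1/t)}$. We use curves with many objects and describe each of them with $O(\log n)$ bits in total.

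\subparagraph{Cheap guides.}
The curve need not run along objects of the optimum. Any input object squeezed between two nearby optimal objects serves equally well. We call it a \emph{guide}. For an optimal object $u$, consider the input objects that follow $u$ through the current region. If their number drops only a little during the next levels of the recursion, then many of them are valid guides, and a few bits suffice to name one. Their number can halve only $\log n$ times, so the costs telescope. The lengths of the guides are encoded by a separate amortization argument.

\subparagraph{Separators with prices.}
Guides are cheap only on average. Standard planar separators with vertex costs depend on the sum of the \emph{squared} costs, which would ruin the telescoping. We prove a separator theorem in which the loss is linear in the costs (Theorem~\ref{thm:sep}).

\subparagraph{Short dependencies.}
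Each guide is described relative to an earlier region, and a dynamic program cannot remember all earlier regions. We therefore work in rounds. Each round gets rid of all but $O(1)$ old guides on the boundary of a region. Round $r$ refers to the round obtained by clearing the lowest one-bit of $r$, so a description depends on only $O(\log\log k)$ rounds.

\subsection{Related work}

Independent set of segments is NP-hard~\cite{KN90}. Agarwal and Mustafa~\cite{AM06} gave an $n^{1/2+o(1)}$-approximation. Fox and Pach~\cite{FP11} obtained $n^{\eps}$ for curves that pairwise intersect a bounded number of times. Cslovjecsek, Pilipczuk, and W\k{e}grzycki~\cite{CPW24} obtained $\OPT^{\eps}$ for connected subgraphs of a planar graph. Their result is the closest to ours, and it covers non-monotone objects as well. Bonnet and Chang~\cite{BC26} recently extended the QPTAS to all graph classes with strongly edge-sublinear separators.

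Better guarantees are known under restrictions. For rectangles there are ratios $2+\eps$ in the unweighted case~\cite{Galvez21,GRR26} and $O(\log\log n)$ in the weighted case~\cite{CW21}. For unweighted convex polygons with a constant number of edge directions, the ratio is linear in that number~\cite{GHMT24}. There are PTASs for unweighted pseudo-disks~\cite{CH12} and for convex polygons that may be shrunk slightly~\cite{Wiese18}. Parameterized schemes for weighted rectangles and axis-parallel segments appear in~\cite{CPW22}.

Several of our ingredients come from earlier work. Dynamic programming over regions produced by balanced cheap cuts is due to Adamaszek and Wiese~\cite{AW13}, and Chuzhoy and Ene~\cite{CE16} accelerated it for rectangles by working at several nested scales. The reduction to objects on a common line is standard~\cite{AKS98,AM06}. Our counting potential is in the spirit of the entropy arguments in~\cite{BRS11,BC26}, and the references between rounds follow Fenwick's tree~\cite{Fenwick94}. Lemma~\ref{lem:cycle} is a variant of known planar separator theorems~\cite{LT79,Miller86,Djidjev00}. Lemma~\ref{lem:marks} uses the idea behind Doob's upcrossing inequality.

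\section{The Algorithm}\label{sec:alg}

In this section we describe the algorithm and reduce Theorem~\ref{thm:main} to one structural statement, Lemma~\ref{lem:main}. Logarithms are binary.

\subsection{Objects on a common line}

An instance is \emph{stabbed} if all objects meet one vertical line, placed at an extreme $x$-coordinate of an input object. The following standard reduction is proved in Appendix~\ref{apx}.

\begin{lemma}\label{lem:stab}
Suppose that on stabbed instances we can compute in polynomial time a solution of weight at least $|I|\cdot\min_{u\in I}w(u)/\alpha$ for every independent $I$ with $1\le|I|\le k$. Then on all instances we can compute in polynomial time a solution of weight at least $w(I)/O(\alpha\log^2k)$ for every such $I$.
\end{lemma}

From now on $V$ is a stabbed instance with $n$ objects. We try all $k\le n$. We may assume that $k$ exceeds a large constant, since otherwise the heaviest object is good enough. Let
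\[
d:=\lceil\log\log k\rceil,\qquad H:=\lceil(\log n)/d^8\rceil .
\]
Then $d^8H\le2\log n$ and $H\ge\sqrt{\log n}$. In particular, $d$ and $\log\log n$ are $O(\log H)$.

The line divides each object $x$ into two closed \emph{halves} $x^\sigma$, one for each \emph{side} $\sigma\in\{-,+\}$. Halves are only compared with halves of the same side. On each side we sort the halves by horizontal extent, breaking ties arbitrarily. The rank $|a|\in\{1,\dots,n\}$ of a half $a$ is its \emph{length}.

For $t\le\min\{|a|,|b|\}$ we write $a<_tb$ if $a$ lies strictly below $b$ over the horizontal extent of the half of length $t$. We write $a\le_tb$ if $a<_tb$ or $a=b$. We use only the following two properties.
\begin{itemize}
\item[(P1)] The relation $<_t$ is a strict partial order on the halves of length at least $t$, and $a<_tb$ implies $a<_sb$ for $s\le t$.
\item[(P2)] Two halves $a,b$ are disjoint if and only if $a<_tb$ or $b<_ta$, where $t=\min\{|a|,|b|\}$.
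\end{itemize}
Property (P2) holds because, for disjoint halves, the abscissas where $a$ is below $b$ and those where $b$ is below $a$ are closed sets that partition an interval. An independent set is ordered from bottom to top along the line, and this order agrees with every $<_t$.

\subsection{Boxes and the dynamic program}

On each side we add two dummy halves of length $n$, one below and one above all others. A \emph{box} is specified by giving, for each side, lengths $s\le t$, halves $v,v'$ of length at least $s$, and halves $g,g'$ of length at least $t$. It consists of the objects whose half $a$ on each side satisfies
\begin{equation}\label{eq:box}
s\le|a|\le t,\qquad v\le_sa\le_sv',\qquad g<_{|a|}a<_{|a|}g'.
\end{equation}
There are $O(n^{12})$ boxes. They include $V$ and all singletons.

Two sets of objects are \emph{apart} if no object of one intersects an object of the other. Given a family $\K$ of subsets of $V$, we define $\val(K)$ for $K\in\K$ in order of increasing size. It is the maximum of $0$, of $w(x)$ over $x\in K$, and of $\val(K_1)+\val(K_2)$ over all nonempty $K_1,K_2\in\K$ that are apart and contained in $K$. The function $\val$ is monotone under inclusion. An independent set of weight $\val(K)$ can be computed in time polynomial in $|\K|$ and the input size.

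\begin{lemma}\label{lem:main}
We can compute in polynomial time a family $\K$ that contains all boxes and has the following property. For every box $C$ and every independent $I\subseteq C$ with $1\le|I|\le k$, there are boxes $C_i$ and nonempty sets $I_i\subseteq I\cap C_i$ such that
\[
\val(C)\ge\sum_i\val(C_i),\qquad \sum_i|I_i|\ge\frac{|I|}{2^{O(d)}},\qquad |C_i||I_i|\le\max\{1,\,2^{-H}|C||I|\}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On a stabbed instance we output a solution of weight $\val(V)$. Apply Lemma~\ref{lem:main} to $(V,I)$, then to each resulting pair, and so on. Since $|V||I|\le n^2\le2^{2d^8H}$, after $2d^8$ iterations every box is a single object of $I$. At least $|I|/2^{O(d^9)}$ boxes remain. Hence $\val(V)\ge|I|\min_{u\in I}w(u)/2^{O(d^9)}$, and Lemma~\ref{lem:stab} completes the proof.
\end{proof}

We will repeatedly use the greedy bound for hitting sets. If each of $f$ subsets of a weighted ground set has at least an $\eta$ fraction of the total weight, then the greedy algorithm hits all of them with $O(\eta^{-1}\log(f+1))$ elements.

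\section{A Separator Theorem with Prices}\label{sec:sep}

In this section we consider disjoint horizontal segments that meet the $y$-axis. A set $Z$ \emph{separates} two segments if, for each side of the axis, some segment of $Z$ lies between them and extends at least as far on that side as the shorter of the two.

\begin{theorem}\label{thm:sep}
Let $\Seg$ consist of $N\ge2$ such segments. Each $s\in\Seg$ has a weight $\omega(s)\ge0$, a price $m(s)\in[m_0,B]$ with $m_0>0$, and a mass $\mu(s)\in[0,1/20]$, where $\mu(\Seg)=1$. Let $F\subseteq\Seg$ satisfy $\sum_{s\in F}m(s)^2\le B^2$. Then $\Seg$ has a partition into $Z,D,\Seg_1,\Seg_2$ such that
\begin{itemize}
\item $Z$ separates each segment of $\Seg_1$ from each segment of $\Seg_2$, and $\mu(\Seg_1),\mu(\Seg_2)\le9/10$;
\item $m(Z)=O(B)$ and $D\cap F=\emptyset$;
\item $\omega(D)=O\big(\log N\cdot\log(2B/m_0)\big)\cdot\frac1B\sum_{s\in\Seg}\omega(s)m(s)$.
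\end{itemize}
\end{theorem}

We build a plane graph on a subset of the segments and apply the following lemma, which is proved in Appendix~\ref{apx}.

\begin{lemma}\label{lem:cycle}
Let $G$ be a connected plane multigraph whose faces are bounded by at most three edges. Let its vertices have tolls $p(v)>0$, and put $\rho^2=\sum_vp(v)^2$. Let its faces have masses at most $1/10$ that sum to $1$. Then some set of faces has mass in $[1/10,9/10]$ and its boundary is the edge set, modulo $2$, of a closed walk of total toll $O(\rho)$. Removing $O(1)$ edges breaks this walk into simple paths.
\end{lemma}

\subsection{Hubs and trees}

Scale the prices so that $m_0=1$, and let $\lambda:=(\log N)\sum_s\omega(s)m(s)/B^2$. Perturb the extents so that they are positive and distinct, keeping all strict inequalities. Separation after the perturbation implies separation before it. Add at most $20$ segments to $F$ so that every run of consecutive segments outside $F$ has mass at most $1/20$.

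On each side, draw a vertical line before the first endpoint, between any two consecutive endpoints, and after the last endpoint. These lines are the \emph{columns}. Add two \emph{sentinel} segments of price $1$, at the top and at the bottom, that join the two outermost columns.

Let $X$ be a set of segments containing the sentinels. A \emph{wall} is the part of a column between two consecutive segments of $X$ on that column. Contracting each segment of $X$ to a point gives a connected plane multigraph $G(X)$ whose edges are the walls. At most one endpoint lies between two consecutive columns, so each face has at most three edges.

A segment of $\Seg$ has \emph{class} $i\ge1$ if $16^{i-1}\le m(s)<16^i$. We construct sets $X_0\subseteq X_1\subseteq\cdots$, one for each class. In each $G_i:=G(X_i)$ we also construct a spanning forest whose trees have integer \emph{tolls} at most $3\cdot16^i$. The set $X_0$ consists of the sentinels, each forming a tree of toll $3$. Stage $i\ge1$ has three steps.

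First, we define distances on $G_{i-1}$. Subdivide the walls at their crossings with segments of $\Seg$. Give all parts a tiny positive length, less than $1/2$ in total. For each wall $uv$ outside the forest, add the toll of the tree of $u$ to the part at $u$, and likewise for $v$.

Second, we choose the \emph{hubs} of class $i$. A \emph{test} is an interval of a column or an open ball around a vertex of $X_{i-1}$. It \emph{meets} the segments that have a crossing point in it, and $N^{O(1)}$ sets of segments arise in this way. We choose segments of class $i$ so that every test meeting class-$i$ weight more than $\lambda16^i$ meets a chosen one. If class $i$ has total weight $\omega_i$, then $O(\omega_i\log N/(\lambda16^i))$ segments suffice, and none are needed if $\omega_i=0$. The hubs are these segments and the class-$i$ members of $F$. Adding them to $X_{i-1}$ gives $X_i$.

Third, we update the forest. For $v\in X_{i-1}$ let $\dist(v)$ be the distance to the nearest crossing point with a new hub. Call $v$ \emph{captured} if $\dist(v)<16^i$. The integer part of $\dist$ is constant on each tree, so a tree is captured entirely or not at all. Uncaptured trees are crossed by no new hub, and we keep them with their tolls. We join the captured vertices to the new hubs by a shortest-path forest. Each new hub becomes the root of a new tree of toll $3\cdot16^i$.

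\subsection{The cost of a path}

A \emph{visit} of a simple path $P$ in $G_i$ is a maximal subpath that uses only forest edges, possibly a single vertex. Let $\pi_i(P)$ be the sum, over all visits, of the toll of the visited tree.

\begin{lemma}\label{lem:path}
There is a constant $\beta$ such that every simple path $P$ in $G_i$ satisfies the following. Its vertices have total price at most $\pi_i(P)$. For each $c\le i$, the segments of class $c$ crossed by its walls have weight at most $\beta\lambda(\pi_i(P)+16^c)$.
\end{lemma}

\begin{proof}
We use induction, and the case $i=0$ is clear. Suppose that $P$ contains $z$ new hubs. Removing them leaves at most $z+1$ paths $P_j$ in $G_{i-1}$.

Consider the shortest path from a captured vertex to its hub, without the hub. In $G_{i-1}$, each wall between two of its visits has length at least the sum of their tolls. So its $\pi_{i-1}$-value is at most $16^i/2+3\cdot16^{i-1}\le16^i$. A visit of $P$ to a new tree consists of subpaths of two such paths and at most one hub. As $\pi_{i-1}$ is subadditive,
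\[
\sum_j\pi_{i-1}(P_j)+z\cdot16^i\le\pi_i(P).
\]
This gives the bound on the price. It also gives the bound for $c<i$ if $\beta\ge2$. Indeed, the interior of each of the at most $2z$ removed walls meets no hub, so it meets class-$c$ weight at most $\lambda16^c$.

For $c=i$ it suffices to cover the crossing points on the walls of $P$ by $O(1+\pi_i(P)/16^i)$ tests that meet no new hub. There are at most $\pi_i(P)/16^i$ visits to new trees. Each is covered by two open balls, centered at captured vertices $v$ and of radius $\dist(v)$. The two walls next to such a visit are tests themselves.

What remains are at most $1+\pi_i(P)/16^i$ paths through uncaptured vertices, of total length at most $2\pi_i(P)+1$. Their walls have length less than $16^i/2$, and the open ball of radius $16^i$ around an uncaptured vertex meets no new hub. Placing such balls greedily along the paths gives the required cover.
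\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $G=G(X)$ be the graph after the last stage. Every tree is rooted at a sentinel or a hub, so the sum of the squared tolls is
\[
O\Big(1+\sum_{s\in F}m(s)^2+\frac{\log N}{\lambda}\sum_i\omega_i16^i\Big)=O(B^2).
\]
Put the mass of each segment into the face just above it on the $y$-axis. Each face receives at most $1/10$.

Contract the trees, which preserves the faces, and apply Lemma~\ref{lem:cycle}. Lift the walk to a closed walk $W$ in $G$ by inserting tree paths. Modulo $2$, the walk $W$ and the boundary of the chosen faces differ by an even subgraph of a forest. Hence they agree.

Let $Z$ be the set of segments of $\Seg$ that are vertices of $W$. Let $D$ be the set of segments outside $X$ that are crossed by its walls. The walk consists of $O(1)$ walls and $O(1)$ simple paths of $\pi$-value $O(B)$. By Lemma~\ref{lem:path}, $m(Z)=O(B)$, and each of the $O(\log 2B)$ classes contributes $O(\lambda B)$ to $\omega(D)$.

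Color the chosen faces $1$ and the others $2$. A segment outside $Z\cup D$ touches faces of only one color. This defines $\Seg_1$ and $\Seg_2$, both of mass at most $9/10$. Take one segment from each and fix a side. The vertical connection from the endpoint of the shorter segment to the other one avoids all columns and changes color. Hence it crosses a segment of $Z$.
\end{proof}

\section{A Decomposition with Short Descriptions}\label{sec:dec}

In this section we prove Lemma~\ref{lem:main}. Fix a box $C$ and an independent set $I\subseteq C$. From $C$ alone we compute greedily a set $\Net\subseteq C$ that hits every box $C'\subseteq C$ with $|C'|>2^{-H}|C|$. Its size is $O(2^H\log n)\le2^{2H}$.

The decomposition below depends on $I$ and is used only in the analysis. The algorithm will enumerate the descriptions of its parts.

\subsection{Guides and containers}

Number the objects of $I$ from bottom to top. A \emph{block} is an interval of positions, and we identify it with the objects at these positions.

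A \emph{guide} on side $\sigma$ consists of a half $y$ of an object of $\Net$, a \emph{length} $t\le|y|$, and a block $J$, such that $u^\sigma\le_ty\le_tv^\sigma$ for some $u,v\in J$. The guide is \emph{placed} at $J$, and in comparisons it stands for $y$. On each side we also have two \emph{frame} guides. They are the halves $g,g'$ in the specification~\eqref{eq:box} of $C$, have the length $t$ given there, and are placed below and above all of $I$.

A \emph{piece} $(Y,S)$ consists of a set $Y$ of guides, including the frames, and a set $S\subseteq I$ that avoids their blocks. On each side the blocks of the guides are pairwise disjoint. On each side every $u\in S$ also has a \emph{reach}, which is at least $|u^\sigma|$ and at most the length of the frames.

Take two guides of $Y$ that are not both frames, or a guide of $Y$ and a half of an object of $I$ outside its block. By (P1), the one placed lower precedes the other in $<_j$ for all $j$ up to both lengths.

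A \emph{cell} is a pair $(g,g')$ of guides on one side, with $g$ placed lower, such that all guides between them are shorter than both. Its \emph{range} is $(s,t]$. Here $s$ is the largest length of a guide between them, or $0$ if there is none, and $t$ is the smaller of their lengths. Thus the cells whose range contains $j$ are the consecutive pairs among the guides of length at least $j$. We use the following terms.
\begin{itemize}
\item A half $b$ is \emph{in the cell at $j$} if $j\in(s,t]$, $j\le|b|$, and $g<_jb<_jg'$.
\item The cell is \emph{occupied} if some $u\in S$ between $g$ and $g'$ has reach more than $s$. The two guides of an occupied cell are \emph{visible}.
\item The \emph{container} $K(Y,S)$ consists of all $x\in C$ such that, on both sides, $x^\sigma$ is in an occupied cell at every $j\le|x^\sigma|$. It contains $S$.
\item A half $b$ \emph{follows} $u^\sigma$, where $u\in S$, if it is in the same cell as $u^\sigma$ at every $j\le|u^\sigma|$. The \emph{followers} of $u^\sigma$ are the halves of objects of $\Net$ that follow it. Adding guides can only remove followers.
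\end{itemize}
The next two lemmas are consequences of (P1) and (P2). Their proofs are in Appendix~\ref{apx}.

\begin{lemma}\label{lem:cont}
(a) Suppose that a piece $(Y',S')$ arises from $(Y,S)$ by removing objects, decreasing reaches, and adding guides. Suppose also that the block of each added guide contains an object of $S$ whose old reach, on that side, is at least the length of the guide. Then $K(Y',S')\subseteq K(Y,S)$, and no invisible guide of $Y$ becomes visible.

(b) Suppose that for all $u\in S_1$ and $v\in S_2$, and on both sides, some guide of $Y$ between $u$ and $v$ is at least as long as the smaller of their reaches. Then $K(Y,S_1)$ and $K(Y,S_2)$ are apart.
\end{lemma}

\begin{lemma}\label{lem:box}
Let $(Y,S)$ be a piece with at most $T$ visible guides, and let $\emptyset\ne S'\subseteq S$. Then some box $C'\subseteq K(Y,S)$ contains at least $|S'|/T^6$ objects of $S'$ and has the following property. On each side $\sigma$ there are $u,u',v,v'\in S'$ such that, for every $x\in C'$, the half $x^\sigma$ follows $u^\sigma$ and
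\[
|u^\sigma|\le|x^\sigma|\le|u'^\sigma|,\qquad v^\sigma\le_{|u^\sigma|}x^\sigma\le_{|u^\sigma|}v'^\sigma .
\]
\end{lemma}

The \emph{layout} of a piece is the vertical order of its visible guides together with the list of its occupied cells. A guide is the shorter member (ties included) of at most two cells, so the list has at most two entries per visible guide. If an occupied cell has range $(s,t]$ with $s>0$, then a guide of length $s$ inside it is visible, because it bounds the cell of the occupying object at $s$. Hence the container can be computed from $C$, the layout, and the halves and lengths of the visible guides.

\subsection{Rounds}

Let $M_1$ be the power of two in $[|I|,2|I|)$, and set
\[
T:=2^{2d},\qquad\Delta:=T^8,\qquad M_{r+1}:=M_r/\Delta^2,\qquad\delta_r:=M_{r+1}/\Delta,\qquad B:=c_Bd^6H .
\]
The constant $c_B$ is fixed in Section~\ref{sec:loss}, and $k$ is large relative to it. The \emph{blocks of level $r$} partition $\{1,\dots,M_1\}$ into intervals of size $\delta_r$. Each lies in a \emph{parent} block of level $r-1$.

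We start with one piece, consisting of the frames and $I$, with reaches equal to lengths. We perform round $r=1,2,\dots$ as long as $M_r>\max\{2^{-H}|I|,\Delta^5\}$. The number of rounds is $R\le\min\{H,2^d\}$. After round $r\ge0$ the following invariants hold.
\begin{itemize}
\item[(I1)] There are at most $TM_1/M_{r+1}$ pieces. Each has at most $M_{r+1}$ objects, and reaches equal lengths.
\item[(I2)] Each piece contains at most $T/2$ guides added in round $r$, and only $O(1)$ other guides are visible. In particular, at most $T$ guides are visible.
\item[(I3)] If $r\ge1$, each half $u^\sigma$ of an object in a piece has a \emph{witness}. This is a guide of that piece on side $\sigma$, added in round $r$, of length at least $|u^\sigma|$, and placed inside the level-$(r-1)$ block of $u$.
\end{itemize}

Guides are never removed. The guides added in round $r$ have blocks of level $r$, and a piece is only split as in Lemma~\ref{lem:cont}(b). This has two consequences.
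\begin{itemize}
\item[(S1)] If $u$ and $v$ are in different pieces, then on each side $\sigma$ these pieces share a guide between $u$ and $v$ of length at least $\min\{|u^\sigma|,|v^\sigma|\}$.
\item[(S2)] Until the end of round $r$, no guide is placed between two objects of a level-$r$ block. So the remaining objects of such a block lie in one piece.
\end{itemize}
We now describe the five steps of round $r$.

\subparagraph{Step 1: Stopping.}
A piece $(Y,S)$ \emph{stops} if some box $C'\subseteq K(Y,S)$ avoids $\Net$ and contains at least $\delta_r/\Delta$ objects of $S$. It then takes no further part in the process.

In any other piece, applying Lemma~\ref{lem:box} to a set $S'$ with $|S'|\ge\delta_r/(2T)$ yields a box that meets $\Net$. Hence every such $S'$ satisfies the following on each side.
\begin{itemize}
\item[(N1)] Some member of $S'$ has a follower.
\item[(N2)] The length of some object of $\Net$ lies (weakly) between the lengths of two members of $S'$.
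\item[(N3)] If all members of $S'$ have length at least $t$, then $v^\sigma\le_ty\le_tv'^\sigma$ for some $v,v'\in S'$ and some half $y$ of an object of $\Net$.
\end{itemize}
We discard the objects that lack a follower on some side. By (N1) there are at most $\delta_r/T$ of them per piece. Let $L_r$ be the set of objects that remain in pieces that have not stopped. Put $L_0:=I$, and $L_r:=\emptyset$ for $r>R$.

\subparagraph{Step 2: Rounding the lengths.}
Fix a side $\sigma$. Partition $\{1,\dots,n\}$ into \emph{atoms}: each length of an object of $\Net$ is an atom, and so is each maximal interval of other lengths. Build a balanced binary tree over the atoms, of depth $O(H)$. Its nodes are intervals, which we call \emph{slabs}. For a level-$r$ block $J$ and a slab $\nu$ let
\begin{align*}
\inn(J,\nu)&:=|\{u\in L_r\cap J:|u^\sigma|\in\nu\}|,\\
\out(J,\nu)&:=\delta_r/T+|\{u\in L_r\cap J:|u^\sigma|>\max\nu\}|.
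\end{align*}
At level $0$ no slab is marked. At level $r\ge1$, the slab $\nu$ is \emph{marked} for $J$ if $\inn>\out$ and unmarked if $2\,\inn<\out$. Otherwise it has the same status as for the parent of $J$.

The pair $(J,\nu)$ is a \emph{switch} of level $r$ if $\nu$ is marked for $J$ but not for its parent. The switch \emph{concerns} the halves $u^\sigma$ with $u\in L_r\cap J$ and $|u^\sigma|\ge\min\nu$.

\begin{lemma}\label{lem:marks}
The slabs marked for $J$ are closed under taking ancestors, include no atom, and form a tree with $O(d)$ leaves. Summed over the switches of all levels, the number of concerned halves is $O(H|I|)$.
\end{lemma}

\begin{proof}
Passing to a parent slab does not decrease $\inn$ or increase $\out$. Closure under ancestors follows by induction on the level. By (S2) and (N2), every atom has $\inn<\delta_r/(2T)$, so it is unmarked. (For an atom with a single length, use $\delta_r>2T$.)

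The leaves of the marked tree are disjoint and satisfy $2\,\inn\ge\out$. If we list them by decreasing length, $\out$ grows by a factor of at least $3/2$ from each to the next. It stays in $[\delta_r/T,2\delta_r]$, so there are $O(d)$ leaves.

Fix $\nu$. Give a block the potential $\out$ if $\nu$ is marked for it, and $2\,\inn$ otherwise. If all children of a block kept its status, their total potential would be at most its own. Unmarking does not increase the potential, and a switch decreases it by more than $\inn$. So the values $\inn(J,\nu)$ of all switches of $\nu$ sum to at most $2|\{u\in I:|u^\sigma|\in\nu\}|$. A switch concerns at most $\inn+\out\le2\,\inn$ halves, and each length lies in $O(H)$ slabs.
\end{proof}

Fix $J$ and let $A_t:=\{u\in L_r\cap J:|u^\sigma|>t\}$. A \emph{boundary} is $0$ or the largest element of a maximal unmarked slab. Unmarked slabs have $\inn\le\out$, so consecutive boundaries $t'<t$ satisfy $|A_{t'}|\le2|A_t|+\delta_r/T$.

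For each $i\ge0$ with $|A_0|\ge2^i\delta_r/T$, let $t_i$ be the largest boundary with $|A_{t_i}|\ge2^i\delta_r/T$. There are $O(d)$ such indices, and $|A_{t_i}|\le3\cdot2^i\delta_r/T$. We discard $A_{t_0}$, or all of $A_0$ if $t_0$ is undefined. Every other $u\in L_r\cap J$ gets the reach $t_i$, where $i$ is the largest index with $t_i\ge|u^\sigma|$. Then
\begin{equation}\label{eq:six}
\text{at most }6|A_{t_i}|\text{ objects receive index }i.
\end{equation}
We do this on both sides, using the same set $L_r$. Each new reach is smaller than the length of an object of $L_r$ in the same block. By (S2), no new cell becomes occupied.

\subparagraph{Step 3: Choosing guides and prices.}
Consider a block $J$, a side, and a reach $t$ assigned in Step~2. By (N3), applied to $A_t$, there is a guide $(y,t,J)$. Its \emph{record} is $(y,t,\M)$, where $\M$ consists of the slabs $\nu$ with $\min\nu\le t$ that are marked for the \emph{parent} of $J$. This is a tree with $O(d)$ leaves, possibly empty.

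Let $r^*$ arise from $r$ by clearing its lowest one-bit. Let $P^*$ be the ancestor, after round $r^*$, of the piece of $J$. We encode records for a decoder that knows $C$, the records of the guides added to $P^*$ in round $r^*$, the halves and lengths of the visible guides of $P^*$, and the layout of $P^*$. A \emph{code word} names the side and has two further parts. All fields are self-delimiting.

The first part lists the leaves of $\M$ and a slab whose largest element is $t$. Each of these slabs is given by a starting slab and a path down from it. The starting slab is the root, or a slab in the tree of a known record. In the second case it is named by the record, a leaf, and a depth, which takes $O(\log H)$ bits.

The second part gives $y$, either by its index in $\Net$ or as follows. It names an occupied cell $Q$ of $P^*$ whose range contains $1$, and two integers $e,e'=O(H)$.
\begin{itemize}
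\item Let $D_j$ consist of the halves of objects of $\Net$ that, for each $j'\le j$, lie strictly between (in $<_{j'}$) the nearest visible guides of length at least $j'$ below and above $Q$. If these guides do not exist, let $D_j:=\emptyset$. Then $D_1\supseteq\dots\supseteq D_{n+1}=\emptyset$. For an object $u$ of $P^*$ placed in $Q$, the set $D_{|u^\sigma|}$ is the set of followers of $u^\sigma$ in $P^*$.
\item Let $D$ be the largest of the sets $D_j$ with at most $2^e$ elements. The decoder greedily computes a hitting set for those sets $\{b\in D:v\le_tb\le_tv'\}$, over all halves $v,v'$, that are nonempty and have at least $2^{-e'}|D|$ elements.
\item The code word gives the index of $y$ in this hitting set, using $e'+O(\log\log n)$ bits.
\end{itemize}

For each block, side, and reach we fix a guide with a shortest code word. Starting every slab at the root and giving $y$ by its index shows that this word has $O(dH)$ bits.

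Objects with the same level-$r$ block and the same two reaches form a \emph{type}. Each type has two guides, one per side. Its \emph{price} is $H/2^d+d$ plus the number of bits in their code words, so it lies in $[H/2^d,B]$. We write $m_r(u)$ for the price of the type of $u$. Every remaining block contains at least $\delta_r/T$ objects of $L_r$, so a piece has $O(T\Delta^3d^2)=2^{O(d)}$ types.

\subparagraph{Step 4: Cutting.}
We first define how to cut a piece $(Y,S)$, given a set $F$ of at most $T$ of its guides and a mass function.

Draw each type of $S$ as a horizontal segment that extends to both sides by its reaches. Its weight is its number of objects in $S$. Draw each guide of $F$ as a segment that extends to its own side by its length, with weight $0$ and price $B/\sqrt{|F|}$. Stack all segments in the order of their blocks and apply Theorem~\ref{thm:sep}.

Discard the objects of the types in $D$. For each type in $Z$, discard all objects of its block and add its guides to $Y$. If this gives several guides for one block and side, add only the longest. The remaining objects of the types in $\Seg_1$ and in $\Seg_2$ form two pieces with the enlarged set of guides. By Lemma~\ref{lem:cont}, their containers are apart and lie in $K(Y,S)$.

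The cut adds $O(2^dB/H)$ guides, and the prices of their types sum to $O(B)$. The number of objects of types in $D$ is
\begin{equation}\label{eq:cutloss}
O(d^2)\cdot\frac1B\sum_{u\in S}m_r(u).
\end{equation}

We now cut recursively in two stages.
\begin{enumerate}
\item Let $F$ be the set of visible guides from earlier rounds, without the frames. While $|F|$ exceeds a suitable constant, cut with the uniform mass on $F$.

A guide of $F\cap\Seg_2$ is separated from all objects of the first new piece, so it is invisible there, and vice versa. Moreover $|F\cap Z|=O(\sqrt{|F|})$. So $|F|$ drops to at most $0.95|F|$ in both new pieces. This stage has depth at most $14\log T$.

\item While $|S|>M_{r+1}$, cut with $F=\emptyset$ and with mass proportional to weight. This is allowed because a type has at most $\delta_r\le|S|/20$ objects. This stage has depth $O(d)$, with at most $M_1/M_{r+1}$ cuts at each depth.
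\end{enumerate}
The number of resulting pieces, including empty ones, is at most
\[
T^{15}M_1/M_r+O(d)M_1/M_{r+1}\le TM_1/M_{r+1}.
\]
This also bounds the number of cuts. Each piece has received $O(d\,2^dB/H)\le T/2$ guides.

\subparagraph{Step 5: Cleaning.}
Reset all reaches to the lengths. For each block $J'$ of level $r-1$ and each side, let $v$ be the longest remaining object of $J'$. Discard the objects of $J'$ that are in the piece of $v$. These are at most $M_{r+1}=\delta_{r-1}/\Delta$ objects.

For every other remaining $u\in J'$, (S1) gives a guide between $u$ and $v$ of length at least $|u^\sigma|$. By (S2) for round $r-1$, this guide was added in round $r$, so it is a witness. We drop the empty pieces. Now (I1)--(I3) hold.

\subsection{The family of containers}

\begin{lemma}\label{lem:desc}
Given the specification of $C$, the container of each piece produced by a cut can be computed in polynomial time from a string of $O(\log n)$ bits.
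\end{lemma}

\begin{proof}
The \emph{certificate} of the initial piece is empty. The certificate of a piece after round $r\ge1$ consists of
\begin{itemize}
\item the certificate of its ancestor after round $r^*$,
\item the code words of all its guides from round $r$,
\item the halves and lengths of its $O(1)$ other visible guides, at $O(H)$ bits each (the frames are known from $C$),
\item its layout, at $O(d)$ bits per visible guide.
\end{itemize}
By induction, the first item provides everything needed to decode the second. The piece went through $O(d)$ cuts in round $r$, and every price exceeds the lengths of its code words by at least $d$. So the last three items take $O(dB)$ bits. The recursion has depth at most $1+\log R=O(d)$. A certificate therefore has $O(d^2B)=O(d^8H)=O(\log n)$ bits.

Now consider a piece created during round $r$. We take the certificate of its ancestor after round $r-1$, the code words of its guides from round $r$, and its layout. The number $r^*$ arises from $r-1$ by clearing zero or more lowest one-bits. So this certificate contains the one needed to decode the new code words.
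\end{proof}

We let $\K$ consist of all boxes and of all sets obtained by running this decoder on every box specification and every string of the length given by Lemma~\ref{lem:desc}. Malformed strings are ignored. This takes polynomial time and does not depend on $I$.

\subsection{Bounding the loss}\label{sec:loss}

The next lemma contains the telescoping argument. It bounds the prices of round $r$ in hindsight, using the pieces at the start of round $r+2$.

\begin{lemma}\label{lem:price}
We have $\sum_r\sum_um_r(u)=O(d^3H|I|)$, where $u$ ranges over the objects that receive a price in round $r$.
\end{lemma}

\begin{proof}
Let $u\in L_r$ and $a=u^\sigma$. Let $\Phi_r(a)$ be the logarithm of the number of followers of $a$ at the start of round $r$. It lies in $[0,2H]$ and does not increase with $r$. Let $\new_r(a)$ be the number of switches of levels $r^*,\dots,r$ that concern $a$. Define
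\[
c_r(a):=\begin{cases}
d\log H+d\cdot\new_r(a)+\Phi_{r^*+1}(a)-\Phi_{r+2}(a)&\text{if }u\in L_{r+2},\\
dH&\text{otherwise.}
\end{cases}
\]

Fix a block $J$, a side $\sigma$, and a reach $t$ of round $r$. Let $\ell$ be the length of the shortest code word for them. We claim that $\ell=O(c_r(u^\sigma))$ for at least half of the objects $u\in A_t$.

This holds for every $u\notin L_{r+2}$. If $A_t\cap L_{r+2}\ne\emptyset$, let $v$ and $v'$ be its lowest and highest members. We ignore the objects that share a piece with $v$ or $v'$ at the start of round $r+2$. There are at most $2M_{r+2}=2\delta_r/\Delta\le|A_t|/2$ of them. Let $u\in A_t\cap L_{r+2}$ be any other object, and let $a=u^\sigma$. We construct a code word with $O(c_r(a))$ bits.

Consider the first part. Each listed slab $\nu$ is marked for the parent of $J$ or is a child of a slab marked for $J$. Moreover $\min\nu\le t<|a|$. If $r^*\ge1$, the decoder knows the record of the witness of $a$ from round $r^*$. Its tree contains every slab with minimum at most $|a|$ that is marked for the level-$(r^*-1)$ block of $u$. So every proper ancestor of $\nu$ outside this tree belongs to a switch counted by $\new_r(a)$. If $r^*=0$, the same holds with the empty tree. Starting each path at the deepest ancestor in the known tree, or at the root, we use $O(d(\log H+\new_r(a)))$ bits.

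Consider the second part. At the start of round $r+2$, by (S1), the piece of $u$ has guides longer than $t$ between $v$ and $u$ and between $u$ and $v'$. So each of the $2^{\Phi_{r+2}(a)}$ followers $b$ of $a$ at that time satisfies $v^\sigma<_tb<_tv'^\sigma$.

Let $Q$ be the cell of $P^*$ that contains $a$ at $1$, and choose
\[
e:=\lceil\Phi_{r^*+1}(a)\rceil,\qquad e':=\lceil e-\Phi_{r+2}(a)\rceil .
\]
The decoder's set $D$ contains all followers of $a$ in $P^*$, and hence all the halves $b$ above. They make up at least a $2^{-e'}$ fraction of $D$. So the hitting set contains a half $y$ with $v^\sigma\le_ty\le_tv'^\sigma$, and $(y,t,J)$ is a guide. The second part has $O(e'+\log H)$ bits. This proves the claim.

By the claim, $\ell|A_t|=O(\sum_{u\in A_t}c_r(u^\sigma))$. We combine this with~\eqref{eq:six} and sum over the $O(d)$ indices of each block and side. This gives
\[
\sum_um_r(u)\le(H/2^d+d)|I|+O(d)\sum_ac_r(a).
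\]
The first term sums to $O(dH|I|)$ over the $R\le\min\{H,2^d\}$ rounds. It remains to show $\sum_r\sum_ac_r(a)=O(d^2H|I|)$.

Each integer lies in $O(d)$ of the intervals $[r^*,r+2]$, namely in $O(1)$ for each position of the lowest one-bit of $r$. So the differences of $\Phi$ sum to $O(dH|I|)$. By Lemma~\ref{lem:marks}, the terms $d\cdot\new_r(a)$ sum to $O(d^2H|I|)$. Since $R\log H=R\log R+R\log(H/R)\le(d+1)H$, the terms $d\log H$ also sum to $O(d^2H|I|)$. Finally, each object lies in $L_r\setminus L_{r+2}$ for at most two values of $r$, so the terms $dH$ sum to $O(dH|I|)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We first count the discarded objects. In each round an object takes part in $O(d)$ cuts. By~\eqref{eq:cutloss} and Lemma~\ref{lem:price}, the sets $D$ of all cuts account for $O(d^6H|I|/B)$ objects. The hidden constant does not depend on $c_B$, so this is at most $|I|/4$ when $c_B$ is large enough.

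The other losses in round $r$ are at most
\[
\underbrace{M_1\delta_r/M_r}_{\text{Step 1}}+\underbrace{6M_1/T}_{\text{Step 2}}+\underbrace{T^2M_1\delta_r/M_{r+1}}_{\text{blocks of guides}}+\underbrace{2M_1/\Delta}_{\text{Step 5}}=O(|I|/T).
\]
Over the at most $2^d=\sqrt T$ rounds, they sum to at most $|I|/4$. So at least half of $I$ lies in \emph{final} pieces, meaning those that stopped and those present after round $R$.

From each final piece $(Y,S)$ we take one box $C_i\subseteq K(Y,S)$ and put $I_i:=S\cap C_i$.
\begin{itemize}
\item If the piece stopped in round $r$, we take the box that made it stop. Then $|I_i|\ge M_r/\Delta^4\ge|S|/\Delta^4$. The box avoids $\Net$, so $|C_i|\le2^{-H}|C|$.
\item Otherwise, if $M_{R+1}\le2^{-H}|I|$, we apply Lemma~\ref{lem:box} with $S'=S$. Then $|S|/T^6\le|I_i|\le2^{-H}|I|$.
\item Otherwise $|S|\le M_{R+1}\le\Delta^5$, and we take a single object of $S$.
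\end{itemize}
Hence $\sum_i|I_i|\ge|I|/(2\Delta^5)=|I|/2^{O(d)}$, and each pair satisfies the required bound on $|C_i||I_i|$.

Containers only shrink during the process. Each cut produces two containers that are apart, and both belong to $\K$ by Lemma~\ref{lem:desc}. Induction over the tree of cuts gives $\val(C)\ge\sum_i\val(C_i)$.
\end{proof}

\section{Open Problems}

Theorem~\ref{thm:main} does not give a constant ratio. A constant ratio for segments remains open, and so does a PTAS. Our ratio arises from $O(d^8)$ applications of Lemma~\ref{lem:main}, each of which loses a polylogarithmic factor. The $d^8$ is the overhead of our encoding, and a constant overhead would give a polylogarithmic ratio.

A second question concerns arbitrary polygons and curves. We use monotonicity to order the optimum along a line and to measure by a single number how far a guide extends. Neither step has an obvious analogue for objects that cross the line many times.

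Finally, it would be interesting to have a parameterized approximation scheme in the sense of~\cite{GKW19} for segments with arbitrary directions.

\begin{thebibliography}{99}\small
\bibitem{AHW19} A.~Adamaszek, S.~Har-Peled, and A.~Wiese. Approximation schemes for independent set and sparse subsets of polygons. \emph{J. ACM} 66(4), 2019.
\bibitem{AW13} A.~Adamaszek and A.~Wiese. Approximation schemes for maximum weight independent set of rectangles. \emph{FOCS}, 2013.
\bibitem{AKS98} P.~K. Agarwal, M.~van Kreveld, and S.~Suri. Label placement by maximum independent set in rectangles. \emph{Comput. Geom.} 11, 1998.
\bibitem{AM06} P.~K. Agarwal and N.~H. Mustafa. Independent set of intersection graphs of convex objects in 2D. \emph{Comput. Geom.} 34, 2006.
\bibitem{BRS11} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.
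\bibitem{BC26} \'E.~Bonnet and Y.~Chang. QPTAS for max weight independent set in graphs with strongly edge-sublinear separators. arXiv:2610.16025, 2026.
\bibitem{CW21} P.~Chalermsook and B.~Walczak. Coloring and maximum weight independent set of rectangles. \emph{SODA}, 2021.
\bibitem{CH12} T.~M. Chan and S.~Har-Peled. Approximation algorithms for maximum independent set of pseudo-disks. \emph{Discrete Comput. Geom.} 48, 2012.
\bibitem{CE16} J.~Chuzhoy and A.~Ene. On approximating maximum independent set of rectangles. \emph{FOCS}, 2016.
\bibitem{CPW22} J.~Cslovjecsek, M.~Pilipczuk, and K.~W\k{e}grzycki. Parameterized approximation for maximum weight independent set of rectangles and segments. arXiv:2212.01620, 2022.
\bibitem{CPW24} J.~Cslovjecsek, M.~Pilipczuk, and K.~W\k{e}grzycki. A polynomial-time $\OPT^\eps$-approximation algorithm for maximum independent set of connected subgraphs in a planar graph. \emph{SODA}, 2024.
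\bibitem{Djidjev00} H.~N. Djidjev. Partitioning planar graphs with vertex costs: algorithms and applications. \emph{Algorithmica} 28, 2000.
\bibitem{Fenwick94} P.~M. Fenwick. A new data structure for cumulative frequency tables. \emph{Softw. Pract. Exp.} 24, 1994.
\bibitem{FP11} J.~Fox and J.~Pach. Computing the independence number of intersection graphs. \emph{SODA}, 2011.
\bibitem{GRR26} R.~Gajjala, R.~Raman, and S.~Ray. Guillotine cuts for rectangle packings and independent sets. arXiv:2612.06102, 2026.
\bibitem{Galvez21} W.~G\'alvez, A.~Khan, M.~Mari, T.~M\"omke, M.~R. Pittu, and A.~Wiese. A $(2+\eps)$-approximation algorithm for maximum independent set of rectangles. arXiv:2106.00623, 2021.
\bibitem{GHMT24} F.~Grandoni, E.~Husi\'c, M.~Mari, and A.~Tinguely. Approximating the maximum independent set of convex polygons with a bounded number of directions. arXiv:2402.07666, 2024.
\bibitem{GKW19} F.~Grandoni, S.~Kratsch, and A.~Wiese. Parameterized approximation schemes for independent set of rectangles and geometric knapsack. \emph{ESA}, 2019.
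\bibitem{KN90} J.~Kratochv\'il and J.~Ne\v{s}et\v{r}il. Independent set and clique problems in intersection-defined classes of graphs. \emph{Comment. Math. Univ. Carolin.} 31, 1990.
\bibitem{LT79} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.} 36, 1979.
\bibitem{Miller86} G.~L. Miller. Finding small simple cycle separators for 2-connected planar graphs. \emph{J. Comput. Syst. Sci.} 32, 1986.
\bibitem{Mitchell21} J.~S.~B. Mitchell. Approximating maximum independent set for rectangles in the plane. \emph{FOCS}, 2021.
\bibitem{Wiese18} A.~Wiese. Independent set of convex polygons: from $n^\eps$ to $1+\eps$ via shrinking. \emph{Algorithmica} 80, 2018.
\end{thebibliography}

\appendix
\section{Omitted Proofs for Sections \ref{sec:alg}--\ref{sec:dec}}\label{apx}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
Consider the vertical lines at extreme $x$-coordinates of objects, and the open strips bounded by two such lines or by $\pm\infty$. For each strip and each line, solve the stabbed instance of the objects that lie in the strip and meet the line. Then choose a best collection of disjoint strips by weighted interval scheduling.

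For the analysis, take the line through the median left endpoint of $I$. The objects of $I$ that meet it form a group. Recurse on the objects strictly to its left and on those strictly to its right. There are at most $1+\log k$ levels, and the groups of one level lie in disjoint strips. Keep the heaviest level.

In each group, drop the objects lighter than $1/(2k)$ times the heaviest one. This loses at most half of the weight. Divide the rest into $O(\log k)$ classes in which weights differ by a factor of at most $2$. Applying the assumed guarantee to the heaviest class of each group proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
Fix a vertex $z$. Let $f(v)$ be the least toll of a path from $z$ to $v$, counting both ends. For $\tau\ge p(z)$, call a face \emph{$\tau$-inner} if it has a vertex $v$ with $f(v)\le\tau$. These faces are connected in the dual graph. The components of the other faces in the dual are the \emph{$\tau$-holes}.

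A hole and its complement are both connected in the dual, so the hole is bounded by a cycle. Any two distinct vertices of a face are adjacent. Hence each vertex $v$ of this cycle satisfies $f(v)-p(v)\le\tau<f(v)$. The total toll of the vertices with this property, integrated over $\tau$, is at most $\rho^2$. So there is an unbounded sequence $\tau_1<\tau_2<\cdots$, with $\tau_1\le2\rho$ and gaps at most $2\rho$, such that every $\tau_i$-hole is bounded by a cycle of toll at most $\rho$.

Let $i$ be the first index for which no $\tau_i$-hole has mass more than $9/10$. If some $\tau_i$-hole has mass at least $1/10$, we are done. Otherwise let $U$ be the $\tau_{i-1}$-hole of mass more than $9/10$, or the set of all faces if $i=1$. Merge each $\tau_i$-hole in $U$ into one face by deleting its interior. If $i>1$, do the same with the complement of $U$. In the resulting plane graph $G'$, each face has mass at most $1/10$. It is bounded by a cycle of toll at most $\rho$ or by at most three edges.

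Every vertex of $G'$ outside the boundary of $U$ lies on a $\tau_i$-inner face in $U$. So it is equal or adjacent in $G'$ to a vertex $v$ with $f(v)\le\tau_i$. Follow a cheapest path from $v$ to $z$ until it meets the boundary of $U$, or until it reaches $z$ if $i=1$. This part avoids the $\tau_i$-holes, so it lies in $G'$. Its toll is at most $3\rho$, because $f>\tau_{i-1}$ on $U$ when $i>1$. Hence $G'$ has a spanning tree in which every path has toll $O(\rho)$.

The edges outside this tree form a spanning tree of the dual. Choose a face $\varphi$ whose removal from the dual tree leaves branches of mass at most $1/2$ each. Walk along the boundary of $\varphi$ and collect the branch behind each non-tree edge, until the collected mass is at least $1/10$. It is then at most $6/10$. Each branch is bounded by the fundamental cycle of its edge. Modulo $2$, these cycles sum to the traversed part of the boundary of $\varphi$ together with one tree path. This is the required closed walk.
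\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cont}]
(a) Take an occupied cell of $(Y',S')$ and a value $j$ in its range. It lies within a cell of $Y$ whose range contains $j$. By (P1), every half in the smaller cell at $j$ is in the larger cell at $j$.

We show that the larger cell is occupied in $(Y,S)$. If the smaller cell is bounded by an added guide, then the block of this guide contains an object of $S$ with reach at least $j$, and this object occupies the larger cell. Otherwise the two cells are the same pair of guides, and the object that occupies the smaller cell also occupies the larger one. This gives the inclusion of the containers. A guide of $Y$ that bounds the smaller cell also bounds the larger one, which gives the claim on visibility.

(b) Suppose that $u\in S_1$ and $v\in S_2$ occupy the same cell, with range $(s,t]$. Both have reach more than $s$, while every guide between them has length at most $s$. This contradicts the assumption, so no cell is occupied in both pieces.

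Now let $x_1\in K(Y,S_1)$ and $x_2\in K(Y,S_2)$. On each side $\sigma$, their halves are in different cells at $j=\min\{|x_1^\sigma|,|x_2^\sigma|\}$. By (P1) they are comparable in $<_j$, and by (P2) they are disjoint.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Classify each $x\in S'$ by the cells that contain $x^\sigma$ at $1$ and at $|x^\sigma|$, for both sides. On one side there are at most $T$ choices for the first cell and $T^2$ for the second. So the largest class $S''$ has at least $|S'|/T^6$ members.

Fix a side. Let $u$ and $u'$ be the shortest and longest members of $S''$, with lengths $s$ and $t$. Let $v$ and $v'$ be its lowest and highest members, and let $(g,g')$ be their common last cell. Let $C'$ be the box specified by $s,t,v^\sigma,v'^\sigma,g,g'$ on each side. It contains $S''$.

Let $x\in C'$ and $a=x^\sigma$. No guide on this side is placed between $v$ and $v'$. So for $j\le s$, the inequalities $v^\sigma\le_ja\le_jv'^\sigma$ put $a$ into the common cell of $S''$ at $j$. In particular, $a$ follows $u^\sigma$. For $s<j\le|a|$, the half $a$ is in the cell $(g,g')$, whose range contains $[s,t]$. All these cells are occupied.

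It remains to check $x\in C$. The first two conditions of~\eqref{eq:box} for $C$ hold for all members of $S''$, so by (P1) they hold for $a$. The third holds because $g$ and $g'$ are the frames or are placed between them. Hence $x\in K(Y,S)$.
\end{proof}

\end{document}
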